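\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{result}[thm]{Result}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{exmpl}[thm]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OM}{\Omega}
\newcommand{\wOM}{\widetilde{\Omega}_t}
\newcommand{\bdy}{\partial}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\newcommand{\er}{\operatorname{Re}}
\newcommand{\mi}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\levi}{\mathfrak{L}}

\begin{document}

\title[Nevanlinna zero sets and bumping]{The Henkin--Skoda theorem fails\\ on pseudoconvex domains of finite type}
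\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the Henkin--Skoda theorem, the Blaschke condition characterises the zero sets of the Nevanlinna class on a topologically trivial, strictly pseudoconvex domain. The theorem is known to extend to finite-type domains that lie in $\C^2$ or are lineally convex. We show that it does not extend to pseudoconvex domains of finite type in $\C^n$, $n\geq 3$, even if the boundary is real-algebraic. In $\C^3$, we prove that it fails whenever one boundary point satisfies a condition on its Newton polygon. The proof uses a bumping of sharp order inside a wedge. On these domains, a union of components of a Nevanlinna zero set need not be a Nevanlinna zero set, so no condition of size can replace the Blaschke condition. We also give a smooth counterexample, of infinite type, in $\C^2$.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

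Let $\OM\subset\C^n$ be a smoothly bounded domain and let $\delta$ denote the distance to $\bdy\OM$. A holomorphic function $f$ belongs to the \emph{Nevanlinna class} $N(\OM)$ if the integrals of $\log^+|f|$ over the level sets of $\delta$ stay bounded near $\bdy\OM$. By Green's formula, the zero set $X$ of such an $f\not\equiv0$ satisfies the \emph{Blaschke condition}
\begin{equation}\label{E:Blaschke}
 \int_X\delta\,d\sigma_X<\infty,
\end{equation}
where $\sigma_X$ is $(2n-2)$-dimensional area. We are concerned with the converse:
\begin{itemize}
\item[$(*)$] Let $\OM$ be pseudoconvex and of finite type, and let $X$ be the zero set of some holomorphic function on $\OM$. If $X$ satisfies \eqref{E:Blaschke}, is it the zero set of a function in $N(\OM)$?
\end{itemize}

Henkin \cite{He} and Skoda \cite{Sk} answered $(*)$ affirmatively for strictly pseudoconvex domains, and Dautov--Henkin \cite{DH} treated the weighted classes. The theorem was extended to complex ellipsoids by Bonami--Charpentier \cite{BC}, and to finite-type domains in $\C^2$ by Chang--Nagel--Stein \cite{CNS}. Convex domains of finite type were settled by Bruna--Charpentier--Dupain \cite{BCD}, Cumenge \cite{Cu} and Diederich--Mazzilli \cite{DM}, and lineally convex ones by Charpentier--Dupain--Mounkaila \cite{CDM}. (Some of these statements carry a topological hypothesis, which holds for contractible domains.) As far as we know, $(*)$ has remained open in general, and no smoothly bounded pseudoconvex counterexample has been given.

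Other parts of the two-dimensional theory have recently been shown to break down in higher dimensions. Du \cite{Du} has disproved bounded solvability of $\dbar$ on domains of finite type, and Edigarian \cite{Ed} has found a real-analytic pseudoconvex domain with non-comparable invariant metrics. The failure of an estimate for $\dbar$ does not decide $(*)$, however, since positive closed currents are very special data.

We show that the answer to $(*)$ is negative. The simplest domain to which our results apply is the following.

\begin{exmpl}\label{Ex:basic}
For $n\geq3$, write points of $\C^n$ as $(w,z_1,z_2,z')$ with $z'\in\C^{n-3}$, and set
\[
 \OM_n:=\{|w|^2+|z_1|^6+|z_1|^2|z_2|^4+|z_2|^8+|z'|^2<1\}.
\]
This domain is pseudoconvex and contractible. Its boundary is smooth and real-algebraic, hence of finite type \cite{DF}.
\end{exmpl}

The geometry that we exploit was isolated by Bharali \cite{Bh}, building on Bharali--Stens{\o}nes \cite{BS}. Consider a line along which the lowest-order part of a defining function in $\C^3$ is harmonic. In a wedge around that line, and under a condition on orders of vanishing, the defining function is governed by two subharmonic polynomials of one variable. One is a function of a monomial $z_1^az_2^b$, and the other is a function of $z_2$. Bharali bumps the two separately and obtains a model domain whose orders of contact are sharp.

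Such a wedge contains long annuli $z_1^az_2^b={\rm const}$. Annuli of this kind are also behind Herbort's logarithmic term in the Bergman kernel \cite{Her}. When $a\neq b$, Euclidean volume varies along them like $1/|m|$ for a holomorphic function $m$. The bumping lets us extend $m$ to the whole domain with a sharp estimate. The hypersurface $\{m=1\}$ then behaves like the zeros of an entire function of integer order in Lindel\"of's theorem. Every function that defines it is larger, by a logarithmic factor, than its area predicts, whereas $\{m^2=1\}$ incurs no such loss.

\section{Statement of results}\label{S:results}

Fix $\tau_0\in(0,1)$ so small that the sets $S_\tau:=\{p\in\OM:\delta(p)=\tau\}$, $0<\tau\leq\tau_0$, are smooth parallel hypersurfaces. For $u\geq0$ and $\alpha>0$, write
\[
 \|u\|_0:=\sup_{0<\tau\leq\tau_0}\int_{S_\tau}u\,d\sigma,\qquad
 \|u\|_\alpha:=\int_\OM\delta^{\alpha-1}u\,dV.
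\]
For $\alpha\geq0$, let $N_\alpha(\OM)$ consist of the holomorphic $f$ with $\|\log^+|f|\|_\alpha<\infty$. Thus $N_0(\OM)=N(\OM)$. The Blaschke condition for $N_\alpha$ is $\int_X\delta^{1+\alpha}d\sigma_X<\infty$.

By a \emph{gauge} we mean a non-increasing function $\kappa:(0,\infty)\to[1,\infty)$ with $\kappa(\tau)=o(\log(1/\tau))$ as $\tau\to0$. The constant $1$ is a gauge.

\begin{defn}\label{D:obs}
A closed complex hypersurface $X\subset\OM$ is \emph{$(\alpha,\kappa)$-obstructed} if:
\begin{itemize}
\item[$a)$] $\int_X\delta^{1+\alpha}\kappa(\delta)\,d\sigma_X<\infty$;
\item[$b)$] $X$ is the zero set of a holomorphic function on $\OM$, and is a union of irreducible components of the zero set of some $F\in N_\alpha(\OM)$, $F\not\equiv0$;
\item[$c)$] no $f\in N_\alpha(\OM)$ has zero set $X$, whatever multiplicities are allowed.
\end{itemize}
\end{defn}

A $(0,1)$-obstructed hypersurface is a counterexample to $(*)$. In view of $(b)$, it also rules out any characterisation of the zero sets of $N(\OM)$ by a condition that passes to subvarieties.

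Now let $\OM\subset\C^3$ and $\zeta\in\bdy\OM$. Consider local holomorphic coordinates $(w,z)=(w,z_1,z_2)$, centred at $\zeta$, in which $\OM$ is given by
\begin{equation}\label{E:rho}
 \rho:=\er w+R(z)+(\mi w)\,r(\mi w,z)<0,
\end{equation}
where $R$ and $r$ are smooth and vanish at $0$. Let $R_{ij}$ be the part of the Taylor series of $R$ that has degree $i$ in $(z_1,\overline z_1)$ and degree $j$ in $(z_2,\overline z_2)$. The \emph{Newton polygon} of $R$ is the convex hull of the quadrants $(i,j)+[0,\infty)^2$ for which $R_{ij}\neq0$.

\begin{defn}\label{D:unb}
The point $\zeta$ is \emph{unbalanced} if, in some such coordinates, the Newton polygon has an edge with endpoints $(0,M)$ and $(\mu,\nu)$ such that:
\begin{itemize}
\item $0<\mu<\nu$;
\item neither $R_{0M}$ nor $R_{\mu\nu}$ is pluriharmonic;
\item $R_{ij}=0$ at all other points $(i,j)$ of this edge.
\end{itemize}
\end{defn}

\begin{remark}
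This is a condition on a finite jet of $\bdy\OM$. It arises in the setting of \cite{Bh} as follows. Suppose that the lowest-order part of $R$ is homogeneous of degree $2k$ and vanishes along $\{z_1=0\}$ to order exactly $\mu$, with $0<\mu<k$. Suppose that $R(0,\cdot)$ has finite order $M$, and that pluriharmonic terms of degree at most $M$ have been removed. If $R_{ij}=0$ for $0<i<\mu$, which corresponds to the condition on transversal orders in \cite{Bh}, then $\zeta$ is unbalanced with $\nu=2k-\mu$.

The origin in \cite[Example~1.3]{Bh} is unbalanced too. After interchanging $z_1$ and $z_2$, the relevant edge joins $(0,8)$ to $(2,6)$.
\end{remark}

Our main theorem is the following.

\begin{thm}\label{T:main}
Let $\OM\subset\C^3$ be a smoothly bounded pseudoconvex domain of finite type that has an unbalanced boundary point. Then $\OM$ contains an $(\alpha,\kappa)$-obstructed hypersurface for every $\alpha\geq0$ and every gauge $\kappa$.
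\end{thm}

For Example~\ref{Ex:basic}, the hypersurface can be written down, and the proof is elementary.

\begin{thm}\label{T:ex}
Let $n\geq3$, let $\alpha\geq0$ and let $\kappa$ be a gauge. Then $\OM_n$ contains an $(\alpha,\kappa)$-obstructed complex submanifold. It is a disjoint union of hypersurfaces of the form $\{N^{2/7}z_2^2w^N=\lambda\}$, with $N\in\mathbb{Z}_+$ and $|\lambda|=1$.
\end{thm}

So the theorem of Chang--Nagel--Stein cannot be extended to any higher dimension. Nor can its finite-type hypothesis be dropped.

\begin{thm}\label{T:two}
There is a smoothly bounded, pseudoconvex, complete Reinhardt domain in $\C^2$, strictly pseudoconvex except along one circle, that contains an $(\alpha,1)$-obstructed curve for every $\alpha\geq0$.
\end{thm}

\begin{remark}
We do not know whether $\int_X\delta\log^+(1/\delta)\,d\sigma_X<\infty$ is a sufficient condition on these domains. Our method says nothing about the case $\mu=\nu$.
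\end{remark}

The proof of Theorem~\ref{T:main} has three ingredients.
\begin{itemize}
\item \emph{Step 1.} On a long annulus, one Fourier coefficient of $\log|f|$ detects the zeros of $f$ at every radius (Section~\ref{S:tech}).
\item \emph{Step 2.} Suppose that, at a sequence of scales, there are functions $m$ of controlled size that look like $s^k$ on many annuli. Then suitable level sets of these functions form an obstructed hypersurface (Section~\ref{S:key}).
\item \emph{Step 3.} At an unbalanced point, we bump $\bdy\OM$ in a wedge (Section~\ref{S:bump}). The bumping supplies a plurisubharmonic weight with very small support, from which we construct $m$ (Section~\ref{S:main}).
\end{itemize}
Theorems~\ref{T:ex} and~\ref{T:two} need only the first two steps, and are proved in Section~\ref{S:ex}.

\section{Technical preliminaries}\label{S:tech}

We write $\delta(p)=\dist(p,\bdy\OM)$ for all $p\in\C^n$, and $\OM^t:=\{p:\dist(p,\OM)<t\}$. The Levi form of $u$ is $\levi u$. The constants $c,C>0$, and those implicit in $\lesssim$ and $\asymp$, never depend on the scale $t$. We use three known results.

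\begin{result}[Forn{\ae}ss--Sibony, {\cite[Lemma~2.4]{FS}}]\label{R:FS}
Let $U$ be a subharmonic, non-harmonic polynomial on $\C$ that is homogeneous of degree $d$. There is a continuous subharmonic function $U_1$, positively homogeneous of degree $d$, with $U_1(\eta)\leq U(\eta)-c|\eta|^d$.
\end{result}

\begin{result}[H\"ormander \cite{Ho}, Demailly \cite{De}]\label{R:L2}
$(i)$ Let $W$ be plurisubharmonic on a bounded pseudoconvex domain in $\C^n$, and suppose $i\bdy\dbar W\geq\Theta$, where $\Theta$ is a continuous, positive definite $(1,1)$-form. If $\beta$ is a smooth $\dbar$-closed $(0,1)$-form with $\int|\beta|^2_\Theta e^{-W}<\infty$, then $\dbar v=\beta$ has a solution with $\int|v|^2e^{-W}\leq C_n\int|\beta|_\Theta^2e^{-W}$.

$(ii)$ If $W$ is continuous and subharmonic on $\C$, there is an entire function $g$ with $g(0)=1$ and $\int|g|^2e^{-W}(1+|\eta|^2)^{-3}dA<\infty$.
\end{result}

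\begin{result}[Catlin \cite{Ca}]\label{R:P}
Let $\OM$ be smoothly bounded, pseudoconvex and of finite type. For each $K>0$ there is a $\psi\in\mathcal{C}^\infty(\overline\OM)$ with $0\leq\psi\leq1$ and $\levi\psi(p;v)\geq K|v|^2$ for all $p\in\bdy\OM$ and $v\in\C^n$.
\end{result}

The following consequence is well known; compare \cite{Si2}.

\begin{lem}\label{L:nbhd}
For $\OM$ as in Result~\ref{R:P} and all small $t$, there is a pseudoconvex domain $\wOM$ with $\OM^{2t}\subset\wOM\subset\OM^{8t}$.
\end{lem}

\begin{proof}
Let $\varrho$ be the signed distance, negative in $\OM$. Near $\bdy\OM$, pseudoconvexity gives
$\levi\varrho(v)\geq-C|v||\bdy\varrho(v)|-C|\varrho||v|^2$.
Extend the function $\psi$ of Result~\ref{R:P} smoothly, and put $h=8-2e^\psi$. On a neighbourhood of $\bdy\OM$ we have $2\leq h\leq8$, $e^\psi\geq1/2$ and $\levi\psi(v)\geq K|v|^2/2$. Let $\wOM$ be the domain bounded by $\{\varrho=th\}$. A complex tangent vector $v\neq0$ to this hypersurface satisfies $\bdy\varrho(v)=t\,\bdy h(v)$, so
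\[
 t^{-1}\levi(\varrho-th)(v)\geq2e^\psi\big(\tfrac K2|v|^2+|\bdy\psi(v)|^2-C|v||\bdy\psi(v)|\big)-8C|v|^2.
\]
This is positive once $K$ is large in terms of $C$.
\end{proof}

\begin{lem}\label{L:sub}
Let $\OM$ be smoothly bounded and let $\alpha\geq0$.
\begin{itemize}
\item[$a)$] Let $0<t<\tau_0$, let $u\geq0$ be subharmonic on $\OM^t$, and put $I=\int_{\OM^t}(1+\delta/t)^\alpha u\,dV$. Then, for each compact $K\subset\OM$,
\[
 \|u\|_\alpha+\int_\OM(\delta+t)^{1+\alpha}\Delta u\leq Ct^{\alpha-1}I,\qquad \sup_Ku\leq C_Kt^{\alpha-1}I.
\]
\item[$b)$] Let $f\in N_\alpha(\OM)$, $f\not\equiv0$, and fix $C\geq1$. As $t\to0$, the integral of $|\log|f||$ over $\{p\in\OM:t/C\leq\delta(p)\leq Ct\}$ is $O(t^{1-\alpha})$.
\end{itemize}
\end{lem}

\begin{proof}
$(a)$ The sub-mean value inequality on balls of radius $t$, with Fubini's theorem, gives $\int_{S_\tau}u\,d\sigma\lesssim I/t$ for all $\tau\leq\tau_0$. This bounds $\|u\|_0$, as well as the part of $\|u\|_\alpha$ where $\delta<t$. Where $\delta\geq t$, use $\delta^{\alpha-1}\leq t^{\alpha-1}(\delta/t)^\alpha$.

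For $p\in\OM$, the ball $B_p$ with centre $p$ and radius $(\delta(p)+t)/2$ lies in $\OM^t$, and $\delta+t\asymp\delta(p)+t$ on it. Testing against a cut-off function shows that the mass of $\Delta u$ on the concentric ball of half the radius is $\lesssim(\delta(p)+t)^{-2}\int_{B_p}u$. Summing over a Whitney-type cover bounds the integral of $\Delta u$. The bound on $K$ follows from the sub-mean value inequality on balls of fixed radius.

$(b)$ Fix a point of $\OM$ at which $f\neq0$. For small $\tau$, harmonic measure on $S_\tau$ at this point is comparable to $\sigma$, uniformly in $\tau$. Hence
$\int_{S_\tau}|\log|f||\,d\sigma\leq C\int_{S_\tau}\log^+|f|\,d\sigma+C_f$.
Now integrate over $t/C\leq\tau\leq Ct$.
\end{proof}

The last lemma is a finite form of Lindel\"of's condition, and is proved by the Fourier method of Rubel--Taylor \cite{RT}. For $k\in\mathbb{Z}_+$ and $\ell>0$, put
\[
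 A(k,\ell):=\{s\in\C:e^{-\ell}<|s|^k<e^\ell\},\qquad d\omega_k:=k|s|^{-k-2}dA(s).
\]
If $s=e^{x/k+i\theta}$, then $d\omega_k=e^{-x}dx\,d\theta$. Let $J$ be the arc $\{|\lambda|=1,\ |\lambda-1|\leq1/10\}$.

\begin{lem}\label{L:ann}
Let $\ell\geq4$, and let $h$ be holomorphic on $A(k,\ell)$ with $|s^{-k}h(s)-1|\leq1/10$. Let $\Lambda\subset J$ have $q$ elements. If $f$ is holomorphic on $A(k,\ell)$ with zero set $h^{-1}(\Lambda)$, then
\[
 \int_{A(k,\ell)}|\log|f||\,d\omega_k\geq c\,q\ell,
\]
where $c>0$ is an absolute constant.
\end{lem}

\begin{proof}
Let $\lambda\in\Lambda$. Where $|s^k-1|=1/2$, we have $|(h-\lambda)-(s^k-1)|\leq1/4$. By Rouch\'e's theorem, $h-\lambda$ has a zero in each of the $k$ components of $\{|s^k-1|<1/2\}$. Also, every zero of $h-\lambda$ satisfies $|s^{-k}-1|=|s^{-k}h-\lambda|\leq1/5$. So $f$ has finitely many zeros $s_i$, and at least $kq$ of them. Listing them with multiplicity, we get
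\[
 \Sigma:=\sum_is_i^{-k},\qquad\er\Sigma\geq4kq/5.
\]

Let $\widehat u(x)=\frac1{2\pi}\int_0^{2\pi}\log|f(e^{x/k+i\theta})|e^{-ik\theta}d\theta$. The function $\log|f|-\sum_i\log|1-s/s_i|$ is harmonic, so its $k$-th Fourier coefficient has the form $Ae^x+Be^{-x}$. The $k$-th coefficient of $\log|1-s/s_i|$ is $-s_i^{-k}e^x/2k$ for $x<-1$, and is $-\overline{s}_i^{\,k}e^{-x}/2k$ for $x>1$. Hence
\[
 e^{-x}\widehat u(x)=
 \begin{cases}A-\Sigma/2k+Be^{-2x},&-\ell<x<-1,\\ A+B'e^{-2x},&1<x<\ell.\end{cases}
\]
The functions $1$ and $e^{-2x}$ are linearly independent, and their span is invariant under translation. So there is an absolute $c_0>0$ such that, for all $A_1,B_1\in\C$, the integral of $|A_1+B_1e^{-2x}|$ over any unit interval is at least $c_0|A_1|$. Therefore
\[
 \frac1{2\pi}\int|\log|f||\,d\omega_k\geq c_0\lfloor\ell-1\rfloor\big(|A-\Sigma/2k|+|A|\big)\geq\frac{c_0\ell}{2}\cdot\frac{2q}{5}.\qedhere
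\]
\end{proof}

\section{Unbalanced points: bumping in a wedge}\label{S:bump}

Let $\zeta$ be an unbalanced boundary point of a smoothly bounded pseudoconvex domain in $\C^3$. In the coordinates of Definition~\ref{D:unb}, put
\begin{gather*}
 d:=\gcd(\mu,\nu),\qquad a:=\mu/d,\qquad b:=\nu/d,\qquad\xi:=z_1^az_2^b,\\
 E:=R_{\mu\nu}+R_{0M},\qquad\N:=|\xi|^d+|z_2|^M.
\end{gather*}
Part $(a)$ below is essentially \cite[Theorem~3]{BS}, and the bumping in $(b)$ follows \cite[Section~5]{Bh}. We need the bumping only in the region described in $(c)$. For this reason, no hypothesis on the rest of the Levi-degeneracy set is required.

\begin{prop}\label{P:bump}
With the above notation:
\begin{itemize}
\item[$a)$] $R_{\mu\nu}=U(\xi)$, where $U$ is a subharmonic, non-harmonic homogeneous polynomial of degree $d$. The polynomial $R_{0M}$ is subharmonic, and $d$ and $M$ are even.
\item[$b)$] There are continuous subharmonic functions $\widetilde U$ and $\widetilde u$, positively homogeneous of degrees $d$ and $M$, such that
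\[
 G(z):=\widetilde U(\xi)+\widetilde u(z_2)\leq E(z)-c\,\N(z).
\]
Moreover, there is an entire $g$ with $g(0)\neq0$ and $(1+|\eta|^2)|g(\eta)|\leq e^{\widetilde U(\eta)}$.
\item[$c)$] There are $\theta_1\in(1/M,1/\nu)$ and $c>0$ with the following property. If $\tau$ is small, $|w|\leq\tau$, $\N(z)\leq\tau$ and $|z_2|\geq\tau^{\theta_1}$, then
\[
 |z|\leq\tau^c,\qquad|\rho-\er w-E|\leq\tau^{1+c}.
\]
\end{itemize}
\end{prop}

\begin{proof}
$(a)$ Let $(i,j)$ be a vertex of the Newton polygon. Choose $p,q>0$ so that the line $pX+qY=1$ supports the polygon and meets it only at $(i,j)$. As $\eps\to0$,
\[
 \eps^{-1}\rho(\eps w,\eps^pz_1,\eps^qz_2)\longrightarrow\er w+R_{ij}(z)
\]
in $\mathcal{C}^2$ on compact sets. The limiting hypersurface is pseudoconvex, so $R_{ij}$ is plurisubharmonic.

The function $s\mapsto R_{\mu\nu}(e^{-bs}z_1,e^{as}z_2)$ is subharmonic on $\C$. It is bounded because $a\nu=b\mu$, so it is constant. Since $\gcd(a,b)=1$, each monomial of $R_{\mu\nu}$ is therefore a monomial in $\xi$ and $\overline\xi$. Setting $z_2=1$ shows that $U$ is subharmonic. It is not harmonic, since $R_{\mu\nu}$ is not pluriharmonic. The Laplacians of $U$ and $R_{0M}$ are non-zero, non-negative homogeneous polynomials, so their degrees are even.

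$(b)$ Apply Result~\ref{R:FS} to $R_{0M}$ to get $\widetilde u$, and to $U$ to get $U_1$. Put $\widetilde U=(U+U_1)/2$. Then
$U_1+c|\eta|^d\leq\widetilde U\leq U-c|\eta|^d$,
which gives the bound on $G$. Take $g$ from Result~\ref{R:L2}$(ii)$ with $W=2U_1$. By homogeneity and continuity, $U_1$ oscillates by $o(|\eta|^d)$ on the unit disc centred at $\eta$, as $\eta\to\infty$. The sub-mean value inequality gives $\log|g(\eta)|\leq U_1(\eta)+o(|\eta|^d)$. A small multiple of $g$ is as required.

$(c)$ Put $l_\theta(i,j)=i(1-\nu\theta)/\mu+j\theta$, and let $\mathcal{S}$ be the set of $(i,j)\neq(0,M),(\mu,\nu)$ with $R_{ij}\neq0$. By hypothesis, $l_{1/M}>1$ on $\mathcal{S}$. Both coefficients of $l_{1/M}$ are positive, as $\nu<M$. So if $\theta_1>1/M$ is close enough to $1/M$, there is a $c_1>0$ such that, for all $\theta\in[1/M,\theta_1]$, both coefficients of $l_\theta$ are at least $c_1$ and $l_\theta\geq1+c_1$ on $\mathcal{S}$.

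In the given region, $|z_2|=\tau^\theta$ for one such $\theta$, and $|z_1|\leq\tau^{(1-\nu\theta)/\mu}$. Thus $|z|\lesssim\tau^{c_1}$, and $|R_{ij}|\lesssim\tau^{1+c_1}$ for $(i,j)\in\mathcal{S}$. The same bound holds for a Taylor remainder of order at least $2/c_1$, and for $(\mi w)\,r$. Any $c<c_1$ will do.
\end{proof}

\section{The key proposition}\label{S:key}

In this section, $\OM\subset\C^n$ is any smoothly bounded domain, and $\alpha\geq0$ is fixed.

\begin{defn}\label{D:block}
A \emph{block of scale $t$}, with constant $C$, consists of a holomorphic function $m$ on $\OM^t$, a Borel set $T\subset\{p\in\OM:t/C\leq\delta(p)\leq Ct\}$, numbers $\V>0$, $\ell\geq4$ and $k\in\mathbb{Z}_+$, and a measurable family of holomorphic maps $\Gamma_u:A(k,\ell)\to T$, indexed by a probability space, such that:
\begin{itemize}
\item[(R1)] $\int_{\OM^t}(1+\delta/t)^\alpha\log(1+|m|^2)\,dV\leq C\V$;
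\item[(R2)] $|s^{-k}m(\Gamma_u(s))-1|\leq1/10$ for all $u$ and $s$;
\item[(R3)] $\V\iint H(\Gamma_u(s))\,d\omega_k(s)\,du\leq C\int_TH\,dV$ for every Borel function $H\geq0$.
\end{itemize}
A sequence of blocks with a common constant is \emph{resonant} if $t_j\to0$, $\ell_j\to\infty$, and:
\begin{itemize}
\item[(R4)] there is a compact $K\subset\bdy\OM$ such that each neighbourhood of $K$ contains all but finitely many $T_j$, and each $m_j(K)$ has at most one point on the unit circle.
\end{itemize}
\end{defn}

For a gauge $\kappa$, put $\kappa^*(t):=\sup_{0<\tau\leq t}\kappa(\tau)\tau/t$. Then $\kappa^*\geq1$, and
\begin{equation}\label{E:kappa}
 \delta^{1+\alpha}\kappa(\delta)\leq\kappa^*(t)(\delta+t)^{1+\alpha}.
\end{equation}
As $\tau\log(1/\tau)$ increases near $0$, we have $\kappa^*(t)=o(\log(1/t))$. If $\kappa\equiv1$, then $\kappa^*\equiv1$.

\begin{prop}\label{P:key}
Suppose that $\OM$ has a resonant sequence with $\kappa^*(t_j)=o(\ell_j)$. After passing to a subsequence, there are finite sets $\Lambda_j\subset J$ such that
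\[
 X:=\bigcup_jX_j,\qquad X_j:=\OM\cap m_j^{-1}(\Lambda_j),
\]
is $(\alpha,\kappa)$-obstructed.
\end{prop}

\begin{proof}
Put $\eps_j:=\V_jt_j^{\alpha-1}$ and $u_j:=\log(1+|m_j|^2)$. Taking $H=1$ in (R3) gives $\V_je^{\ell_j}\lesssim t_j$, so $\ell_j\eps_j\to0$. By (R1) and Lemma~\ref{L:sub}$(a)$,
\begin{equation}\label{E:uj}
 \|u_j\|_\alpha\lesssim\eps_j,\qquad\sup_{K'}u_j\leq C_{K'}\eps_j\quad\text{for compact }K'\subset\OM.
\end{equation}
In particular, $m_j\to0$ locally uniformly in $\OM$.

\smallskip
\noindent\textbf{Step 1.} \emph{Choosing the level sets.}
By (R2), $m_j$ is not constant. The function $\log^+|m_j|\leq u_j$ is the mean of $\log|m_j-\lambda|$ over the unit circle. So the Poincar\'e--Lelong formula and Lemma~\ref{L:sub}$(a)$ show that the mean of
\[
 B_j(\lambda):=\int_{\OM\cap\{m_j=\lambda\}}(\delta+t_j)^{1+\alpha}d\sigma
\]
is $\lesssim\eps_j$. By Chebyshev's inequality and (R4), there are infinitely many $\lambda\in J\setminus m_j(K)$ with $B_j(\lambda)\leq C'\eps_j$, where $C'$ is independent of $j$. Call these values \emph{good}.

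We select the subsequence and the sets $\Lambda_j$ inductively, renumbering as we go. Suppose that $X_1,\dots,X_{j-1}$ have been defined using good values. Their closures miss $K$, and $T_1,\dots,T_{j-1}$ are relatively compact in $\OM$. So we may take the $j$-th block so far along the sequence that:
\begin{itemize}
\item $T_j$ misses $X_1,\dots,X_{j-1}$, and $|m_j|<1$ on $T_1,\dots,T_{j-1}$;
\item $\ell_j\eps_j\leq1$ and $\kappa^*(t_j)\leq4^{-j}\ell_j$.
\end{itemize}
Let $\Lambda_j$ consist of $q_j:=\lceil2^j/(\ell_j\eps_j)\rceil$ good values. Then
\begin{equation}\label{E:qj}
 X\cap T_j=X_j\cap T_j,\qquad q_j\ell_j\eps_j\geq2^j,\qquad q_j\eps_j\kappa^*(t_j)\leq2^{1-j}.
\end{equation}

\smallskip
\noindent\textbf{Step 2.} \emph{Verifying Definition~\ref{D:obs}.}
The family $\{X_j\}$ is locally finite in $\OM$, so $X$ is a closed hypersurface. By \eqref{E:kappa} and \eqref{E:qj},
\[
 \int_X\delta^{1+\alpha}\kappa(\delta)\,d\sigma_X\leq C'\sum_jq_j\eps_j\kappa^*(t_j)<\infty.
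\]
This is $(a)$. By \eqref{E:uj}, the series $\sum q_j|m_j|^2$ converges locally uniformly. Hence so do the products
\[
 f_0:=\prod_j\prod_{\lambda\in\Lambda_j}\Big(1-\frac{m_j}\lambda\Big)e^{m_j/\lambda},\qquad
 F:=\prod_j\prod_{\lambda\in\Lambda_j}\Big(1-\frac{m_j^2}{\lambda^2}\Big).
\]
The zero set of $f_0$ is $X$. The function $F\not\equiv0$ vanishes on $X$, and $\log^+|F|\leq\sum q_ju_j$. So $F\in N_\alpha(\OM)$ by \eqref{E:uj}, and $(b)$ holds.

Finally, suppose that $f\in N_\alpha(\OM)$ has zero set $X$. Let $\Gamma_u$ belong to the $j$-th block. By \eqref{E:qj} and (R2), Lemma~\ref{L:ann} applies to $f\circ\Gamma_u$ and $h=m_j\circ\Gamma_u$. Then (R3) and Lemma~\ref{L:sub}$(b)$ give
\[
 q_j\ell_j\V_j\lesssim\int_{T_j}|\log|f||\,dV\leq C_f\,t_j^{1-\alpha}.
\]
Thus $q_j\ell_j\eps_j$ is bounded, contrary to \eqref{E:qj}. This proves $(c)$.
\end{proof}

\section{The proofs of Theorems~\ref{T:ex} and~\ref{T:two}}\label{S:ex}

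In the constructions that follow, $T$ is the union of the annuli $\Gamma_u(A(k,\ell))$, and $du$ is normalised Lebesgue measure. We use the inequality $\log(1+y)\leq4\min(y,y^{1/4})$. It shows that
\begin{equation}\label{E:elem}
 |m|^2\lesssim e^{4x-S},\ \ S\geq0\quad\Longrightarrow\quad\log(1+|m|^2)\lesssim e^{-S/4}\min(e^{4x},e^x).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:ex}]
Write $\OM_n=\{|w|^2+P<1\}$. For large even $N$, put
\[
 t=1/N,\qquad m=N^{2/7}z_2^2w^N,\qquad\V=t^{n-1-2/7},\qquad k=2,\qquad\ell=\tfrac1{30}\log N.
\]
Choose $C_0$ so that $D:=C_0+N(1-|w|^2-P)\geq0$ on $\OM_n^t$. Then $1+\delta/t\lesssim1+D$. With $x=\log(N^{1/7}|z_2|)$,
\[
 |m|^2\leq e^{4x+N(|w|^2-1)}=e^{C_0+4x-D-NP}.
\]
Apply \eqref{E:elem} with $S=D+NP$, and use $P\geq|z_1|^2|z_2|^4+|z'|^2$. Integration in $w$, $z'$ and $z_1$ contributes factors $\lesssim t$, $t^{n-3}$ and $t|z_2|^{-4}$ respectively. The integral in (R1) is therefore
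\[
 \lesssim t^{n-1}N^{2/7}\int_{-\infty}^\infty\min(e^{4x},e^x)e^{-2x}dx\lesssim\V.
\]

Let $u=(w,\xi,z')$ range over the set $1-5t<|w|^2<1-4t$, $|\xi|^2<t$, $|z'|^2<t$. Its volume is $\asymp t^{n-1}$, and $|w|^N\asymp1$ on it. Define $\Gamma_u(s)=(w,z_1,z_2,z')$ by
\[
 z_2=N^{-1/7}w^{-N/2}s,\qquad z_1=\xi/z_2^2.
\]
Then $m\circ\Gamma_u=s^2$, which gives (R2). Since $|s|^{\pm1}<N^{1/60}$,
\[
 |z_2|^8\lesssim t^{8/7-8/60}=o(t),\qquad|z_1|^6\lesssim t^{3-12/7-12/60}=o(t).
\]
Hence $t<1-|w|^2-P<5t$ on $T$, so $T\subset\OM_n$ and $\delta\asymp t$ there. The map $(u,s)\mapsto\Gamma_u(s)$ is injective, with real Jacobian $\asymp N^{2/7}|s|^{-4}$. This gives (R3). The sets $T$ tend to the circle $K=\{|w|=1\}\cap\bdy\OM_n$, on which $m=0$. So (R4) holds, and Proposition~\ref{P:key} applies for every gauge.

The non-zero level sets of $m$ are smooth. On $\OM_n\cap\{|m|=1\}$, we have $|z_2|\geq N^{-1/7}$ and $|z_2|^8\leq1-|w|^2\leq(\log N)/N$. If we start with a sufficiently sparse sequence of $N$'s, the sets $X_j$ are therefore disjoint.
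\end{proof}

The next construction superposes small perturbations at widely separated scales, a device that we take from Sibony \cite{Si1}.

\begin{proof}[Proof of Theorem~\ref{T:two}]
Let $h$ be a smooth convex function of $\log|z|$ that equals $0$ for $|z|\leq1/2$ and $\log|z|$ for $|z|\geq2$. Then $h\geq\log^+|z|$. Put $r_j=2^{-4^j}$ and $t_j=r_j^{\,j}$, and define
\[
 \psi(z)=\sum_{j\geq1}4t_jh(z/r_j),\qquad\vartheta(z)=\int_0^{|z|^2}e^{-1/y}dy,\qquad
 \OM=\{|w|^2e^{\psi(z)}+\vartheta(z)<1\}.
\]
The series converges with all its derivatives. The defining function is plurisubharmonic, strictly so where $z\neq0$, and its gradient does not vanish on $\bdy\OM$. So $\OM$ is a smoothly bounded complete Reinhardt domain, strictly pseudoconvex off $K=\{z=0,\ |w|=1\}$.

Fix a large $j$ and drop it from the notation. Put
\[
 N=k=1/t,\qquad r_*=r^{2/3},\qquad m=(r_*/r)^2w^N,\qquad\V=tr_*^2,\qquad\ell=\tfrac12\log(1/r).
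\]
Choose $C_0$ so that $D:=C_0+N(1-|w|^2e^\psi)\geq0$ on $\OM^t$. Again $1+\delta/t\lesssim1+D$. Since $N\psi\geq4\log(|z|/r)$, we have $|m|^2\leq e^{C_0+4x-D}$ with $x=\log(r_*/|z|)$. Integration in $w$ contributes a factor $\lesssim t$, and the area element in $z$ contributes $2\pi r_*^2e^{-2x}dx$. So \eqref{E:elem} gives (R1).

For $u\in\C$ with $r_*/4<|u|<r_*/2$, define
\[
 \Gamma_u(s)=(w,z):=\big((r/r_*)^{2/N}s,\ us^{-N/2}\big).
\]
Note that $N$ is even. We have $m\circ\Gamma_u=s^N$, which gives (R2). On $T$, we have $2r\leq|z|\leq r^{5/12}$. There the terms of $\psi$ with index less than $j$ vanish, while those with index greater than $j$, together with $\vartheta$, add up to $o(t)$. It follows that
\[
 \log(|w|^2e^\psi)=4t\log(|u|/r_*)+o(t),
\]
so $T\subset\OM$ and $\delta\asymp t$ on $T$. The map $(u,s)\mapsto\Gamma_u(s)$ is injective, with real Jacobian $\asymp|s|^{-N}$, and $|s|\asymp1$. This gives (R3). The sets $T$ tend to $K$, on which $|m|>1$. Proposition~\ref{P:key} applies with $\kappa\equiv1$.
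\end{proof}

\section{The proof of Theorem~\ref{T:main}}\label{S:main}

We keep the notation of Section~\ref{S:bump}. For each small $t$, we shall construct a block with $\ell\asymp\log(1/t)$, in such a way that $T$ shrinks to $\zeta$ as $t\to0$. Then (R4) holds with $K=\{\zeta\}$, and Proposition~\ref{P:key} gives the theorem. Near $\zeta$, volume in the coordinates $(w,z)$ is comparable to Euclidean volume, and $|\rho|\asymp\delta$.

Fix $\theta_0$ and $\eps>0$ with $1/M<\theta_0-\eps<\theta_0+\eps<\theta_1$, and put
\[
 \gamma:=\frac\nu\mu-1,\qquad L:=\log\frac1t,\qquad x:=\log|z_2|+\theta_0L,\qquad\V:=t^{2+2/\mu-2\gamma\theta_0}L^2.
\]
The hypothesis $\mu<\nu$ is used through $\gamma>0$.

\smallskip
\noindent\textbf{Step 1.} \emph{A weight with small support.}
Let $\wOM$ be as in Lemma~\ref{L:nbhd}, and define
\[
 \B:=\{|w|\leq tL^3,\ \N(z)\leq tL^3,\ x\geq-\eps L\},\qquad\B':=\B\cap\wOM.
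\]
Apply Proposition~\ref{P:bump}$(c)$ with $\tau=tL^3$. It shows that $\B$ is compact and shrinks to $\zeta$, and that on $\B$
\begin{equation}\label{E:model}
 \rho=\er w+E+o(t),\qquad t\leq|z_2|\leq1,\qquad x\leq L.
\end{equation}
Since $\rho\lesssim t$ on $\B'$, there is a constant $C_1$ such that $D:=C_1-(\er w+E)/t\geq0$ on $\B'$. Set
\[
 S:=D+\frac{\N}t+\frac{(\mi w)^2}{t^2L^4},\qquad
 \Psi:=\frac{\er w+G(z)}t+\frac{\er(w^2)}{t^2L^4}.
\]
The function $\Psi$ is continuous and plurisubharmonic. Its last term localises in $\mi w$, as the substitution $w\mapsto w+Kw^2$ does in \cite{FS,Bh}.

On $\B'$ we have $|\er w|\lesssim t(1+S)$, and therefore
\[
 \frac{(\er w)^2}{t^2L^4}\leq\frac{|\er w|}{tL}\lesssim\frac{1+S}L.
\]
By the bumping, $(\er w+G)/t\leq C_1-D-c\,\N/t$. For small $t$, we conclude that on $\B'$
\begin{gather}
 \Psi\leq C-cS,\qquad\delta\lesssim t(1+S),\label{E:Psi}\\
 S\geq cL^2\quad\text{wherever }|w|\geq tL^3/4\text{ or }\N\geq tL^3/4.\label{E:far}
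\end{gather}
Moreover, for each $c'>0$ and each Borel function $H\geq0$ on $\mathbb{R}$,
\begin{equation}\label{E:vol}
 \int_{\B'}e^{-c'S}H(x)\,dV\leq C(c')\,\V\int_{-\infty}^\infty H(x)e^{-2\gamma x}dx.
\end{equation}
Indeed, integration in $\er w$ and $\mi w$ contributes $t$ and $tL^2$. Since $\N\geq|z_1|^\mu|z_2|^\nu$, integration in $z_1$ contributes $t^{2/\mu}|z_2|^{-2\nu/\mu}$. Finally, the area element in $z_2$ contributes $2\pi|z_2|^2dx$, and $|z_2|=t^{\theta_0}e^x$.

Let $\Phi:=\Psi/2+2\gamma x$. By \eqref{E:model}--\eqref{E:far}, $\Phi<0$ on $\wOM\cap\bdy\B$ for small $t$. Hence
\[
 \varphi:=\max(\Phi,0)\ \text{ on }\B',\qquad\varphi:=0\ \text{ on }\wOM\setminus\B
\]
defines a continuous plurisubharmonic function on $\wOM$. Where $\varphi>0$, we have $x\geq-C$ and $\varphi\leq2e^{\Phi/2}\lesssim e^{\gamma x-cS}$. So \eqref{E:Psi} and \eqref{E:vol} give
\begin{equation}\label{E:phi}
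 \int_{\wOM}(1+\delta/t)^\alpha\varphi\,dV\lesssim\V.
\end{equation}

\smallskip
\noindent\textbf{Step 2.} \emph{Constructing $m$.}
Put $\eta:=t^{-1/d}\xi$ and $\beta:=2/d-2/\mu+2\gamma\theta_0$. With $g$ as in Proposition~\ref{P:bump}$(b)$, define
\[
 m_0:=t^{-\beta}\big(z_1^{a-1}z_2^{b-1}\big)^2\,g(\eta)\exp\Big(\frac wt+\frac{w^2}{t^2L^4}\Big).
\]
Since $|z_1^{a-1}z_2^{b-1}|=|\xi|^{1-1/a}|z_2|^\gamma$,
\begin{equation}\label{E:m0}
 |m_0|=e^{2\gamma x}|\eta|^{2-2/a}|g(\eta)|\exp\er\Big(\frac wt+\frac{w^2}{t^2L^4}\Big)\leq e^{2\gamma x+\Psi-\widetilde u(z_2)/t}.
\end{equation}
If $|x|\leq\eps L$, then $|z_2|^M=o(t)$. Using $\varphi\geq0$ and $\varphi\geq\Phi$ in turn, we obtain
\begin{equation}\label{E:m0phi}
 |m_0|e^{-\varphi}\lesssim e^{-cS}\min(e^{2\gamma x},1)\quad\text{on }\B'\cap\{|x|\leq\eps L\}.
\end{equation}

Let $\chi_0:\mathbb{R}\to[0,1]$ be smooth, supported in $(-1/2,1/2)$, and equal to $1$ on $[-1/4,1/4]$. The function
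\[
 \chi:=\chi_0\Big(\frac{|w|}{tL^3}\Big)\chi_0\Big(\frac{\N}{tL^3}\Big)\chi_0\Big(\frac x{\eps L}\Big)
\]
is smooth, with compact support in the interior of $\B$. We shall correct $\chi m_0$ to a holomorphic function on $\wOM$.

Let $p$ denote the Euclidean variable. Fix $r_0>0$ so that the coordinates are defined, with $|z_2|\leq1$, near the closed ball $\{|p-\zeta|\leq2r_0\}$. Put
\[
 h:=\max\big(|z_2|^{1/L},\ r_0^{-2}|p-\zeta|^2-1\big)
\]
on this ball, and let $h$ be the second entry of the maximum elsewhere. Then $h$ is plurisubharmonic, is bounded on $\wOM$ uniformly in $t$, and equals $|z_2|^{1/L}\geq1/e$ on $\B$. With $\delta_t:=\dist(\cdot,\bdy\wOM)$, let
\[
 W:=2\varphi+h+|p|^2-\alpha\log(\delta_t/t).
\]
As $\wOM$ is pseudoconvex, $W$ is plurisubharmonic, and
\[
 i\bdy\dbar W\geq\Theta:=i\bdy\dbar|p|^2+\chi_1\frac{i\,dz_2\wedge d\overline z_2}{4eL^2|z_2|^2}.
\]
Here $0\leq\chi_1\leq1$ is continuous, is supported in the interior of $\B$, and equals $1$ on the support of $\chi$. We have $\delta_t\lesssim\delta+t$ on $\wOM$, and $\delta_t\gtrsim\delta+t$ on $\OM^t$. Consequently,
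\begin{equation}\label{E:W}
 e^{-W}\lesssim(1+S)^\alpha e^{-2\varphi}\ \text{ on }\B',\qquad
 e^{-W}\gtrsim(1+\delta/t)^\alpha e^{-2\varphi}\ \text{ on }\OM^t.
\end{equation}

The term of $\dbar\chi$ that comes from the third factor has bounded $\Theta$-norm and is supported where $|x|\geq\eps L/4$. The other two terms have norm $\lesssim1/t$. By \eqref{E:far}, they are supported where $S\geq cL^2$. Thus \eqref{E:vol}, \eqref{E:m0phi} and \eqref{E:W} give
\[
 \int_{\wOM}|m_0\dbar\chi|_\Theta^2e^{-W}dV\lesssim\V\Big(\int_{|x|\geq\eps L/4}e^{-2\gamma|x|}dx+t^{-2}e^{-cL^2}\Big)\lesssim\V\,t^{\gamma\eps/2}.
\]
By Result~\ref{R:L2}$(i)$, there is a $v$ such that $m:=\chi m_0-v$ is holomorphic on $\wOM$ and
\begin{equation}\label{E:v}
 \int_{\OM^t}(1+\delta/t)^\alpha|v|^2e^{-2\varphi}dV\lesssim\V\,t^{\gamma\eps/2}.
\end{equation}
By \eqref{E:Psi}, \eqref{E:vol} and \eqref{E:m0phi}, the same integral with $\chi m_0$ in place of $v$ is $\lesssim\V$. Since $\varphi\geq0$,
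\[
 \log(1+|m|^2)\leq2\varphi+|m|^2e^{-2\varphi}.
\]
Together with \eqref{E:phi}, this proves (R1).

\smallskip
\noindent\textbf{Step 3.} \emph{The annuli.}
Choose integers $a',b'$ with $aa'+bb'=1$. The formulas
\[
 z_1=\xi^{a'}y^{-b},\qquad z_2=\xi^{b'}y^a
\]
define coordinates $(\xi,y)$ on $(\C\setminus\{0\})^2$. In them,
\begin{equation}\label{E:jac}
 dV(z)=\Big|\frac{z_1z_2}\xi\Big|^2dA(\xi)\frac{dA(y)}{|y|^2},\qquad m_0=Q(w,\xi)\,y^k,\qquad k:=2(b-a),
\end{equation}
for some holomorphic function $Q$.

Fix a closed disc $\Delta_0\subset\C\setminus\{0\}$ on which $g\neq0$ and $|U|\leq1$. Let $u=(w,\xi)$ range over the set
\[
 -4t<\er w<-3t,\qquad|\mi w|<tL^2,\qquad t^{-1/d}\xi\in\Delta_0,
\]
which has volume $\asymp t^{2+2/d}L^2$. For such $u$, the formula in \eqref{E:m0} and the definition of $m_0$ give
\begin{equation}\label{E:size}
 |m_0|\asymp e^{2\gamma x}\asymp t^{-\beta}|\xi/(z_1z_2)|^2.
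\end{equation}
Put $\ell:=\gamma\eps L/4$. For $s\in A(k,\ell)$, let $\Gamma_u(s)$ be the point with coordinates $w$, $\xi$ and $y=Q(u)^{-1/k}s$, using a measurable choice of the root. Then $m_0\circ\Gamma_u=s^k$. Let $T$ be the union of these annuli.

By \eqref{E:size}, $|x|\leq\eps L/8+C$ on $T$. Hence $\N\lesssim t$ on $T$, and $T\subset\B$. By \eqref{E:model}, $\rho=\er w+tU(\eta)+o(t)$ lies between $-6t$ and $-t$ there. So $T\subset\OM$, $\delta\asymp t$ on $T$, and $T$ shrinks to $\zeta$. By \eqref{E:jac} and \eqref{E:size},
\[
 dV\asymp t^{-\beta}|s|^{-k-2}dA(w)\,dA(\xi)\,dA(s)\quad\text{on }T.
\]
Since $t^{2+2/d-\beta}L^2=\V$, this proves (R3).

It remains to check (R2). Around a point $p\in T$, take the polydisc with radii $c_2t$, $c_2|\xi|$ and $c_2|y|$ in the coordinates $(w,\xi,y)$, where $c_2>0$ is small and fixed. By \eqref{E:model}, it lies in $\OM\cap\B$. On it we have $\chi=1$, so $v$ is holomorphic, and $\varphi\leq C+2\gamma\max(x(p),0)$. Its volume is $\asymp\V L^{-2}e^{-2\gamma x(p)}$, and the volume density in \eqref{E:jac} varies on it by a bounded factor. The sub-mean value inequality and \eqref{E:v} give, at $p$,
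\[
 |v|^2\lesssim L^2e^{2\gamma x+4\gamma\max(x,0)}\,t^{\gamma\eps/2}.
\]
Dividing by $|m_0|^2\asymp e^{4\gamma x}$, we get
\[
 \Big|\frac m{m_0}-1\Big|^2\lesssim L^2e^{2\gamma|x|}t^{\gamma\eps/2}\lesssim L^2t^{\gamma\eps/4}\quad\text{on }T.
\]
The right-hand side tends to $0$, so (R2) holds for small $t$. The blocks therefore form a resonant sequence with $\ell\asymp\log(1/t)$, and Proposition~\ref{P:key} completes the proof.\qed

\end{document}
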